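\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bs}{\backslash}

\title{Spirality and the dimension of subgroup separable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The spirality of glued fibers is used to obstruct subgroup separability in cubulated groups. We show that a subgroup separable, virtually compact special group has vanishing $L^2$-Betti numbers in all degrees above one. If the group is also hyperbolic, its virtual cohomological dimension is at most three. It follows that two-dimensional subgroup separable special groups are coherent, and that random groups of density below $1/6$ are not subgroup separable.
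\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the restrictions that subgroup separability places on the homology of a group. A subgroup is \emph{separable} if it is an intersection of finite index subgroups. A group is \emph{subgroup separable}, or \emph{LERF}, if all its finitely generated subgroups are separable. We call a group \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex, and \emph{compact special} if it is the fundamental group of a compact special cube complex \cite{HW}. A \emph{hyperbolic} group always means a word hyperbolic group.

Cubulated hyperbolic groups are virtually compact special \cite{Ag2}, so their quasiconvex subgroups are separable \cite{HW}. In a closed hyperbolic $3$-manifold group the remaining finitely generated subgroups are virtual fibers, and the group is LERF. In contrast, arithmetic hyperbolic manifolds of dimension at least four never have LERF fundamental groups, by work of Sun \cite{Su1,Su2} completed in \cite{BSS}. Sun suggests in \cite{Su2} that hyperbolic $3$-manifold groups lie on the border between LERF and non-LERF groups. His arguments start from $3$-manifolds inside the given manifold. They leave open whether some other hyperbolic group of higher dimension could be LERF.

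We answer this question for all cubulated groups, and we find a second obstruction which is already effective in dimension two.

\begin{theorem}\label{main}
Let $G$ be a virtually compact special group which is LERF. Then:
\begin{enumerate}
\item the $L^2$-Betti numbers $b_k^{(2)}(G)$ vanish for all $k\geq2$;
\item if $G$ is hyperbolic, its virtual cohomological dimension is at most $3$.
\end{enumerate}
\end{theorem}

Closed hyperbolic $3$-manifolds attain the bound in (2), and free abelian groups show that hyperbolicity is needed there. The conditions are not sufficient, since some hyperbolic free-by-cyclic groups are not LERF \cite{LNW}. In dimension two, however, they have strong structural consequences.

\begin{corollary}\label{dimensionTwo}
Let $G$ be an infinite virtually compact special group of rational cohomological dimension at most $2$. If $G$ is LERF, then it is virtually free-by-cyclic, with free kernel possibly of infinite rank. In particular $G$ is coherent.
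\end{corollary}

Theorem \ref{main} also allows one to rule out separability by computing a dimension or an Euler characteristic.

\begin{corollary}\label{examples}
None of the following groups is LERF:
\begin{enumerate}
\item a cubulated hyperbolic group which is the fundamental group of a closed aspherical manifold of dimension at least $4$;
\item a hyperbolic Coxeter group of virtual cohomological dimension at least $4$;
\item an infinite virtually compact special group of positive Euler characteristic;
\item an infinite group with a finite $C'(1/6)$ presentation having at least as many relators as generators, none of them a proper power;
\item with probability tending to $1$, a random group of density $0<d<1/6$, or a few-relator random group with $m\geq2$ generators and at least $m$ relators.
\end{enumerate}
\end{corollary}

Some groups in (1) and (2) were treated by Sun; see \cite[Theorem 5.3]{Su1} for real hyperbolic reflection groups. Item (5) may be compared with Kudlinska's theorem that random groups of deficiency one fail to be LERF with positive probability \cite{Ku}.

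The proof grows out of Liu's spirality character \cite{Liu}, which extends an invariant of Rubinstein and Wang \cite{RW}. When virtual fibers of adjacent pieces of a $3$-manifold are glued together, every gluing compares two degrees. If the ratios of these degrees do not multiply to $\pm1$ around some loop, the glued subgroup is not separable. Sun carried this obstruction to amalgams of $3$-manifold groups \cite{Su1,Su2}, and we borrow from him the device of perturbing a fibered class by means of a virtual retraction. By Kielak's fibering theorem \cite{Ki}, the role of a piece can be played by any quasiconvex subgroup with vanishing first $L^2$-Betti number.

The main difficulty is to find two such pieces in a suitable position when no submanifolds are available. We obtain them as point stabilizers of affine actions over the Linnell division ring. Subgroups on which an $L^2$-cocycle is inner were studied by Peterson and Thom \cite{PT}, and our inequality for their Betti numbers is modeled on Jaikin-Zapirain's work on free groups \cite{Ja}. The closest general results concern finiteness properties. Fisher and S\'anchez-Peralta show that higher $L^2$-Betti numbers of virtually RFRS groups force finitely generated subgroups not of type $\mathrm{FP}_\infty(\Q)$. In an appendix, Linton deduces the dimension bound $3$ for cubulated hyperbolic groups whose finitely generated subgroups are all hyperbolic \cite{FS}. Those arguments do not produce nonseparable subgroups.

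Section \ref{Sec-prelim} collects background. Section \ref{Sec-spirality} constructs a spiral subgroup from two crossing pieces. Section \ref{Sec-affine} studies affine actions, and Section \ref{Sec-crossing} uses them to find the pieces. Section \ref{Sec-flats} reduces the general case to the hyperbolic case and completes the proof of Theorem \ref{main}. The corollaries are derived in Section \ref{Sec-applications}, and Section \ref{Sec-conclusions} lists some questions.

\section{Preliminaries}\label{Sec-prelim}

This section fixes our standing assumptions and states the results that we quote.

\subsection{Special groups and trees}
Let $G=\pi_1(\X)$, where $\X$ is a compact special cube complex. Then $G$ is virtually residually finite rationally solvable (RFRS) \cite{Ag1}. The RFRS and LERF properties pass to subgroups, and the conclusions of Theorem \ref{main} are commensurability invariants. We therefore assume throughout that $G$ is RFRS.

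The lifts to $\tilde\X$ of a hyperplane of $\X$ are pairwise disjoint. They are dual to a tree on which $G$ acts without inversions, with separable edge stabilizers \cite{HW}. Denote these trees by $T_1,\dots,T_r$. The combinatorial distance in $\tilde\X$ is the sum of the distances in the trees. Hence a subgroup which is \emph{elliptic} (fixes a vertex) in every $T_i$ is trivial.

Suppose a group $P$ acts on a tree. A finite connected subgraph of the quotient graph of groups carries a subgroup of $P$, which we call a \emph{finite part}. A finite part acts cocompactly on a subtree, where it has the same stabilizers as $P$. The group $P$ is a directed union of finite parts.

\subsection{$L^2$-homology and fibering}
Let $\D$ be the Linnell division ring of $\Q G$. For $V\leq G$, let $\D_V$ be the division subring generated by $\Q V$. We use the following standard facts; see \cite{Ki,Fi1}. The number
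$$b_k(V)=\dim_\D H_k(V;\D)$$
is the $k$-th $L^2$-Betti number of $V$. If $V'$ has finite index in $V$, then $\D_V=\D_{V'}\otimes_{\Q V'}\Q V$ and $b_k(V')=[V:V']\,b_k(V)$.

Let $\chi:V\to\Z$ be onto, with kernel $N$ and $\chi(t)=1$. Then $\D_V$ is the Ore division ring of fractions of the skew Laurent polynomial ring $\D_N[t^{\pm1}]=\D_N\otimes_{\Q N}\Q V$. Thus $\D_V$ is flat over this ring and embeds in the division ring of series $\D_N((t))$. The latter also contains the Novikov ring $\widehat{\Q V}^\chi=\Q N((t))$.

\begin{theorem}[{Kielak \cite[Theorem 5.2]{Ki}}]\label{kielak}
Let $V$ be a nontrivial finitely generated RFRS group. Let $C_*$ be a complex of finitely generated free $\Q V$-modules with $H_j(\D_V\otimes C_*)=0$ for $j\leq1$. Then there are a finite index subgroup $V'$ and an epimorphism $\chi:V'\to\Z$ such that $H_j(\widehat{\Q V'}^{\pm\chi}\otimes_{\Q V'}C_*)=0$ for $j\leq1$.
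\end{theorem}

A homomorphism $\beta:K\to\Z$ of a finitely generated group is \emph{fibered} if it is nonzero and has finitely generated kernel. By Sikorav's theorem, a nonzero $\beta$ is fibered exactly when $H_1(K;\widehat{\Q K}^{\pm\beta})=0$ \cite[Theorem 3.11]{Ki}. If $\beta$ is fibered and $\alpha:K\to\Z$ is arbitrary, then $n\beta+\alpha$ is fibered for large $n$ \cite{BNS}.

\begin{definition}
A subgroup $K\leq G$ is \emph{rigid} if $K\neq1$ and $b_1(K)=0$. Two subgroups \emph{cross} if their intersection is nontrivial and has infinite index in both.
\end{definition}

Infinite cyclic groups are rigid, and so are finite index subgroups of rigid groups.

\begin{lemma}\label{simultaneous}
Given finitely presented rigid subgroups $K_1,\dots,K_s$ of $G$, there are a finite index subgroup $G'$ and a homomorphism $\beta:G'\to\Z$ which is fibered on each $G'\cap K_i$.
\end{lemma}

\begin{proof}
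Induce to $G$ the chain complexes of the Cayley $2$-complexes of the $K_i$. Applying Theorem \ref{kielak} to their sum gives $G'$ and $\beta$. For $K=G'\cap K_i$ we obtain $H_j(K;\widehat{\Q G'}^{\pm\beta})=0$ for $j\leq1$. The series supported on $K$ form a direct summand of this coefficient module, so $H_j(K;\widehat{\Q K}^{\pm\beta})=0$ as well. The case $j=0$ shows that $\beta|_K\neq0$, and the case $j=1$ shows that it is fibered.
\end{proof}

\subsection{Relative homology}
Let $X$ be a $V$-set, $M$ a right $\Z V$-module, and $C_*$ a free resolution of $\Z$. Define $H_*(V,X;M)$ as the homology of the mapping cone of $M\otimes_V(C_*\otimes\Z X)\to M\otimes_VC_*$. There is a long exact sequence
\begin{equation}\label{LES}
\cdots\to H_{k+1}(V,X;M)\to\bigoplus_{x\in V\bs X}H_k(V_x;M)\to H_k(V;M)\to H_k(V,X;M)\to\cdots,
\end{equation}
where $V_x$ is the stabilizer of $x$. These groups commute with directed unions of groups and of sets. They satisfy Shapiro's lemma, and have Mayer--Vietoris sequences for actions on trees. With $N=\ker\chi$ as above, flatness and Shapiro's lemma give
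\begin{equation}\label{localization}
H_k(V,X;\D_V)=\D_V\otimes_{\D_N[t^{\pm1}]}H_k(N,X;\D_N).
\end{equation}
The case $X=\emptyset$ is ordinary homology.

A point of $X$ is \emph{singular} if its stabilizer is nontrivial. By \eqref{LES} and the five lemma, for $k\geq2$ the group $H_k(V,X;M)$ depends only on the $V$-set of singular points.

\subsection{Quasiconvex subgroups}\label{Subsec-quasiconvex}
In this subsection, and in Sections \ref{Sec-spirality}--\ref{Sec-crossing}, we assume in addition that $G$ is hyperbolic. The following facts are known.
\begin{enumerate}
\item[(Q1)] Quasiconvex subgroups have finite classifying spaces, and the intersection of two of them is quasiconvex. For a quasiconvex $Q$, only finitely many double cosets $QgQ$ have $Q\cap gQg^{-1}\neq1$ \cite{GMRS}. If $Q$ has infinite index in a noncyclic quasiconvex subgroup $K$, its limit set $\partial Q$ is nowhere dense in $\partial K$.
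\item[(Q2)] Every quasiconvex subgroup is separable and is a retract of a finite index subgroup \cite{HW}. Every product $g_0Q_1g_1\cdots Q_sg_s$ with quasiconvex $Q_i$ is closed in the profinite topology \cite{Mi2}.
\item[(Q3)] Given quasiconvex $Q_1,Q_2$, there are finite index subgroups $Q_i'\leq Q_i$ containing $Q_1\cap Q_2$ such that $\langle Q_1',Q_2'\rangle$ is quasiconvex and equals $Q_1'*_{Q_1\cap Q_2}Q_2'$. This is \cite[Theorem 1]{Gi} combined with (Q2).
\end{enumerate}

Vertex and edge stabilizers of the trees $T_i$ are quasiconvex. For a hyperplane stabilizer $W$, some finite index normal subgroup avoids the finitely many double cosets $WgW\neq W$ with $W\cap gWg^{-1}\neq1$. After passing to a finite cover of $\X$, we may thus assume that \emph{the stabilizers of distinct edges of any one $T_i$ intersect trivially}.

The next two lemmas are variants of known results; compare \cite{BW} and \cite{Mi1}.

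\begin{lemma}\label{combination}
If $H\leq G$ acts cocompactly on a subtree $S$ of some $T_i$, with quasiconvex vertex stabilizers, then $H$ is quasiconvex.
\end{lemma}

\begin{proof}
We may assume $S$ has an edge. Give $\tilde\X$ its CAT(0) metric. For the edges $e$ of $S$, choose $H$-equivariantly an $H_e$-orbit $Y_e$ in the hyperplane dual to $e$. For a vertex $v$ of $S$, the set $Y_v=\bigcup_{e\ni v}Y_e$ is a finite union of $H_v$-orbits. Hence the $Y_v$ are uniformly quasiconvex. Their union $Y$ is a finite union of $H$-orbits, and it suffices to show that $Y$ is quasiconvex.

Take an edge path $e_1,\dots,e_n$ in $S$ without backtracking, and points $q_j\in Y_{e_j}$. The geodesic $[q_1,q_n]$ meets the dual hyperplanes in order, at points $z_1=q_1,z_2,\dots,z_n=q_n$. The segments $[z_j,z_{j+1}]$ and $[q_j,q_{j+1}]$ come within a uniform distance of each other. Otherwise, by thinness of quadrilaterals, the hyperplanes dual to $e_j$ and $e_{j+1}$ would stay close along a long segment. Cocompactness would then give a nontrivial element stabilizing both.

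So $[q_1,q_n]$ can be divided into segments, each with endpoints uniformly close to a union of at most two consecutive geodesics $[q_j,q_{j+1}]$. By hyperbolicity each segment stays uniformly close to that union, and hence to $Y$.
\end{proof}

\begin{lemma}\label{products}
A noncyclic quasiconvex subgroup $K$ is not a finite union of products $g_0Q_1g_1\cdots Q_sg_s$, where $g_i\in K$ and the $Q_i$ are quasiconvex of infinite index in $K$.
\end{lemma}

\begin{proof}
Suppose it is. By (Q1) and Baire's theorem, some $\xi\in\partial K$ lies in no translate of the limit set of any $Q_i$ involved. Choose $k_n\to\xi$ in $K$. A geodesic from $1$ to $k_n$ lies uniformly close to a union of boundedly many left cosets of the $Q_i$. Along a subsequence, each of these cosets is constant or leaves every ball. Hence a ray to $\xi$ stays close to finitely many cosets, contrary to the choice of $\xi$.
\end{proof}

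\section{Spirality of glued fibers}\label{Sec-spirality}

Here we glue fibers of two rigid subgroups around a loop with nontrivial spirality, and check directly that the result is not separable.

\begin{proposition}\label{crossingImpliesNonLERF}
If two rigid quasiconvex subgroups of $G$ cross, then $G$ is not LERF.
\end{proposition}

The proof occupies this section.

\subsection{Setup}
Let $K_1,K_2$ be the two subgroups, and put $C=K_1\cap K_2$. Apply Lemma \ref{simultaneous} to $K_1$, $K_2$ and an infinite cyclic subgroup of $C$. After intersecting all groups with a finite index subgroup, we have $\beta:G\to\Z$ which is fibered on $K_1$ and $K_2$ and nonzero on $C$. By (Q3) we may shrink the $K_i$, without changing $C$, so that they generate the amalgam $K_1*_CK_2$.

By (Q1) and Lemma \ref{products}, there is $g\in K_1$ with $C\cap gCg^{-1}=1$. By (Q3), finite index subgroups of $C$ and $gCg^{-1}$ generate a quasiconvex free product. This free product is a retract of a finite index subgroup $G_1\leq G$. Composing with the retraction, we obtain $\alpha:G_1\to\Z$ which is zero on the first free factor and equals $\beta$ on the second.

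Choose $h\in K_2\setminus C$. As $C$ is separable, there is a finite index normal subgroup $G_0$ of $G$ with $G_0\leq G_1$ and $h\notin G_0C$. Put $J_i=K_i\cap G_0$ and $C_0=C\cap G_0$. Homomorphisms to $\Z$ are determined on finite index subgroups, so
$$\alpha=0\ \text{ on } C_0,\qquad \alpha=\beta\neq0\ \text{ on } gC_0g^{-1}.$$
In particular, these two subgroups are not conjugate in $J_1$. We have thus arranged that
\begin{equation}\label{doubleCosets}
g\notin J_1C,\qquad h\notin J_2C.
\end{equation}

\subsection{The spiral subgroup}
Fix $n\geq2$ so large that $\beta_1=n\beta+\alpha$ is fibered on $J_1$. Let $\beta_2$ be the restriction of $\beta$ to $J_2$. Denote the finitely generated kernel of $\beta_i$ by $\Phi_i\leq J_i$. With $D=C_0\cap\ker\beta$, we have
\begin{equation}\label{matching}
\Phi_1\cap C=\Phi_2\cap C=D,\quad \Phi_1\cap gCg^{-1}=gDg^{-1},\quad \Phi_2\cap hCh^{-1}=hDh^{-1}.
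\end{equation}
So the fibers $\Phi_1$ and $\Phi_2$ can be glued along two copies of $D$. The glued group maps onto the finitely generated subgroup
$$H=\langle\Phi_1,\Phi_2,gh^{-1}\rangle.$$
Choose $c\in C_0$ such that $\beta(c)$ generates $\beta(C_0)$. In analogy with \cite[Formula 4.5]{Liu}, the \emph{spirality} of the loop formed by the two gluings is
$$\frac{\beta_1(gcg^{-1})}{\beta_2(hch^{-1})}\cdot\frac{\beta_2(c)}{\beta_1(c)}=\frac{n+1}{n}.$$

Since $C$ has infinite index in $K_2$ and $\beta(C_0)\neq0$, there is some $y\in\Phi_2\setminus C$. Put $w=gcg^{-1}\in J_1$.

\begin{lemma}\label{outside}
The element $wyw^{-1}$ does not belong to $H$.
\end{lemma}

\begin{proof}
In the Bass--Serre tree of $K_1*_CK_2$, let $v_i$ be the vertex with stabilizer $K_i$, and let $e$ be the edge joining $v_1$ to $v_2$. By \eqref{doubleCosets} and \eqref{matching}, the natural maps
$$\Phi_1/D\,\sqcup\,\Phi_1/gDg^{-1}\to K_1/C,\qquad \Phi_2/D\,\sqcup\,\Phi_2/hDh^{-1}\to K_2/C$$
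are injective. Thus the graph of groups with vertex groups $\Phi_1,\Phi_2$ and two edge groups $D$ is immersed in the amalgam, in the sense of Bass \cite{Ba}. Its Bass--Serre tree therefore embeds as an $H$-invariant subtree $S$, whose edges at $v_1$ form the set $\Phi_1e\cup\Phi_1ge$.

The edge $we$ is not in $\Phi_1ge$, by \eqref{doubleCosets}. Nor is it in $\Phi_1e$. Otherwise $w\in\Phi_1C_0$, whereas $\beta_1(w)=(n+1)\beta(c)$ does not lie in $\beta_1(C_0)=n\beta(c)\Z$. So $we$ is not an edge of $S$. Since $y\in K_2\setminus C$, the path from $v_1$ to $wyw^{-1}v_1$ consists of $we$ and $wye$. Hence $wyw^{-1}$ does not preserve $S$.
\end{proof}

\begin{lemma}\label{inside}
Every finite index subgroup $U$ of $G$ containing $H$ contains $wyw^{-1}$.
\end{lemma}

\begin{proof}
As $U$ contains $\Phi_i$, the subgroup $U\cap J_i$ is normal in $J_i$ with finite cyclic quotient. For any integer $j$,
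$$c^j\in U\iff hc^jh^{-1}\in U\iff gc^jg^{-1}\in U.$$
The first equivalence holds because $\beta_2(c)=\beta_2(hch^{-1})$, and the second because $gh^{-1}\in U$. So $c$ and $w$ have the same order in the cyclic group $J_1/(U\cap J_1)$, and they generate the same subgroup there. Write $w=uc^j$ with $u\in U$. Since $c\in J_2$ normalizes $\Phi_2$, we get $w\Phi_2w^{-1}=u\Phi_2u^{-1}\subset U$.
\end{proof}

By Lemmas \ref{outside} and \ref{inside}, $H$ is not separable. Proposition \ref{crossingImpliesNonLERF} follows.

\section{Affine actions}\label{Sec-affine}

This section provides a supply of rigid subgroups and shows that they carry the higher homology.

An \emph{affine action} of $V\leq G$ on a left $\D$-vector space $E$ is an action of the form $g\cdot x=gx+\gamma(g)$, where $\gamma:V\to E$ is a cocycle. Every $g\neq1$ has exactly one fixed point, namely $(1-g)^{-1}\gamma(g)$. The class of $\gamma$ lies in
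$$H^1(V;E)=\mathrm{Hom}_\D(H_1(V;\D),E).$$
A subgroup $H$ fixes a point if and only if this class vanishes on the image of $H_1(H;\D)$. In particular, \emph{every rigid subgroup of $V$ fixes a unique point}.

Let $E_V$ denote the space $H_1(V;\D)$, with an affine action whose class is the identity map. We call it the \emph{universal action} of $V$.

\begin{proposition}\label{affine}
For any affine action of a quasiconvex subgroup $V$ on $E$, the following hold.
\begin{enumerate}
\item $H_k(V,E;\D)=0$ for $k\geq2$, and $H_k(V,E;M)=0$ for $k\geq3$ and all $M$.
\item $\sum_{x\in V\bs E}b_1(V_x)\leq b_1(V)$, with equality if and only if $V$ fixes a point.
\item Every stabilizer $V_x$ is quasiconvex.
\item If $E=E_V$, every nontrivial stabilizer is rigid.
\end{enumerate}
\end{proposition}

We may assume $V\neq1$. The $\D_V$-span of $\gamma(V)$ is finite dimensional and invariant, and it contains all singular points. For the proof we replace $E$ by this span, and identify it with $\D_V^b$.

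\subsection{Free decompositions}
We use the Almost Stability Theorem of Dicks and Dunwoody \cite[Theorem III.8.5]{DD}. Let $B$ be a free $L$-set, and consider an $L$-invariant class of functions $B\to\Q$ under equality outside finite sets. The theorem says that this class is the vertex set of an $L$-tree with finite edge stabilizers.

It follows that a free $\Q L$-module $\Q B$ with an action $g\cdot x=gx+\gamma(g)$ is the vertex set of such a tree. Indeed, the module of all functions $B\to\Q$ is coinduced, so $\gamma(g)=gf-f$ for some function $f$. The map $x\mapsto x+f$ then identifies $\Q B$ equivariantly with an almost equality class.

\begin{lemma}\label{freeDecomposition}
Let $X\subset E$ be a finite union of $V$-orbits. There are a finite index subgroup $V'\leq V$, an epimorphism $\chi:V'\to\Z$ with kernel $N$, and a $V'$-invariant set $X'$ with $X\subset X'\subset E$, with the following property. Every finitely generated $L\leq N$ has finitely many singular orbits in $X'$, their stabilizers are finitely generated, and
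$$H_k(L,X';M)=0\quad\text{for all $k\geq2$ and all $M$.}$$
\end{lemma}

\begin{proof}
\textbf{Step 1.} We first move the action into a Novikov ring. Consider the coordinates of $\gamma(s)$, for $s$ in a finite generating set of $V$, and the coordinates of representatives of the orbits in $X$. As $\Q V$ generates the division ring $\D_V$, these finitely many elements are entries of $Z^{-1}$ for some $n\times n$ matrix $Z$ over $\Q V$ that is invertible over $\D_V$ \cite[Section 7.1]{Co}. Apply Theorem \ref{kielak} to the complex $\Q V^n\to\Q V^n$ given by right multiplication by $Z$. This gives $V'$ and $\chi$. Write
$$R=\Q N((t))\subset\mathcal{L}=\D_N((t)),\qquad \tilde R=R\otimes_{\Q V'}\Q V\subset\tilde{\mathcal L}=\mathcal{L}\otimes_{\Q V'}\Q V.$$
Note that $\D_V\subset\tilde{\mathcal L}$. Right multiplication by $Z$ is bijective on both $\tilde R^n$ and $\tilde{\mathcal L}^n$. Hence $uZ^{-1}\in\tilde R^n$ for every $u\in\Q V^n$. So $\tilde R$ contains the left $\Q V$-span of the entries of $Z^{-1}$. By the cocycle identity, $\gamma(V)$ and $X$ lie in $\tilde R^b$.

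Using coset representatives, identify $\tilde{\mathcal L}^b$ with $\mathcal L^d$, where $d=b[V:V']$. The group $V'$ acts on $\mathcal L^d$ by the same affine formula, preserving $E$ and $Y=R^d$. Each nontrivial element has a unique fixed point in $\mathcal L^d$, and this point lies in $E$. Therefore $X'=Y\cap E$ contains $X$ and has the same singular points as $Y$. It remains to prove the assertions for $Y$.

\medskip\noindent\textbf{Step 2.} Let $Y_m$ be the quotient of $Y$ by the series supported in degrees at least $m$. This is a free $\Q L$-module with an induced affine action, and $Y=\varprojlim Y_m$. Since $L$ is torsion-free, $Y_m$ is the vertex set of an $L$-tree with trivial edge stabilizers. Consequently $H_k(L,Y_m;M)=0$ for $k\geq2$, and a nontrivial element fixes at most one point of $Y_m$. Moreover, $L$ is the free product of a free group and the stabilizers of representatives of the singular orbits. By Grushko's theorem the number
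$$\mu_m=\sum_{y\in L\bs Y_m,\ L_y\neq1}(2\operatorname{rank}L_y-1)$$
is finite.

A nontrivial stabilizer $L_y$, with $y\in Y_m$, acts on the tree with vertex set $Y_{m+1}$. Its singular points there are exactly the singular points of $L$ lying over $y$. By Grushko's theorem again, their contribution to $\mu_{m+1}$ is at most $2\operatorname{rank}L_y-1$. Equality holds only if $L_y$ fixes one of them.

Thus $\mu_m$ is nonincreasing, and so eventually constant. For large $m$, every nontrivial $L_y$ then fixes a compatible sequence of points, that is, a point of $Y$ over $y$. By uniqueness of fixed points, $Y\to Y_m$ restricts to an $L$-equivariant bijection of singular points. All the assertions follow.
\end{proof}

\subsection{Homology of the stabilizers}
In Lemma \ref{freeDecomposition}, passing to the union over $L$ gives $H_k(N,X';M)=0$ for $k\geq2$. By \eqref{localization}, $H_k(V',X';\D_{V'})=0$ for $k\geq2$. By the Mayer--Vietoris sequence for the action of $V'$ on a line through $\chi$, we also have $H_k(V',X';M)=0$ for $k\geq3$.

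Any class in $H_k(V,E;\D_V)$ comes from a finite union of orbits $X$. Choose $V'$ and $X'$ for this $X$. Under the Shapiro isomorphism $H_k(V,E;\D_V)\cong H_k(V',E;\D_{V'})$, the class comes from $X'$. So it vanishes when $k\geq2$. Extending scalars to $\D$ gives the first half of (1).

Suppose the second half fails. As $V$ has finite cohomological dimension, there is a largest $k\geq3$ with $H_k(V,E;M)\neq0$ for some $M$. For $V'$ of finite index, the transfer to $H_k(V',E;M)$ is induced by the embedding of $M$ in its coinduced module. It is injective, because $H_{k+1}(V,E;-)=0$. However, each class comes from some $X$, and is killed by the transfer to the corresponding $V'$. This contradiction proves (1).

By (1) and \eqref{LES}, the map
$$\bigoplus_{x\in V\bs E}H_1(V_x;\D)\to H_1(V;\D)$$
is injective, and the class of $\gamma$ vanishes on its image. This gives the inequality in (2). If equality holds, the class is zero and $V$ fixes a point; the converse is clear. For the universal action the image is zero, which gives (4).

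\subsection{Quasiconvexity of the stabilizers}
We first show that $V_x$ is finitely generated. Apply Lemma \ref{freeDecomposition} to the orbit of $x$. Since $V'$ is finitely presented, it is an HNN extension whose base and associated subgroups are finitely generated subgroups of $N$ \cite[Theorem A]{BS}. Let $H=V'_x$ act on the Bass--Serre tree.

If $B$ is the base, the $H$-orbits of vertices correspond to the $B$-orbits in $V'\cdot x\subset X'$, with conjugate stabilizers. The same applies to edges. By the lemma, the quotient graph of groups has only finitely many nontrivial vertex and edge groups, and these are finitely generated. Hence $H=H_0*F$, with $H_0$ finitely generated and $F$ free. By (2),
$$\operatorname{rank}F-1\leq b_1(H)\leq b_1(V')<\infty.$$
So $H$ and $V_x$ are finitely generated.

Now induct on the number of trees $T_i$ in which $V$ is not elliptic. If there are none, $V$ is trivial. Otherwise let $T$ be one of them. The vertex stabilizers $V_v$ in $T$ are quasiconvex and are elliptic in more trees than $V$. By induction, each $V_x\cap V_v=(V_v)_x$ is quasiconvex. Being finitely generated, $V_x$ acts cocompactly on a subtree of $T$. Lemma \ref{combination} gives (3), and Proposition \ref{affine} is proved.

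\section{Existence of crossing subgroups}\label{Sec-crossing}

We now produce the configuration required in Section \ref{Sec-spirality}. No LERF assumption is made here.

\begin{proposition}\label{existence}
Suppose that $G$ has cohomological dimension at least $4$, or that $b_k(G)>0$ for some $k\geq2$. Then two rigid quasiconvex subgroups of $G$ cross.
\end{proposition}

Call a subgroup $H$ \emph{excessive} if $H_k(H;\D)\neq0$ for some $k\geq2$, or if $H_k(H;M)\neq0$ for some $k\geq4$ and some module $M$. The group $G$ is excessive, since homological and cohomological dimensions agree for groups with finite classifying spaces. If a directed union or a free product is excessive, then so is one of its terms.

\subsection{A minimal subgroup}
Choose an excessive quasiconvex subgroup $K^0$ which is elliptic in as many of the $T_i$ as possible. Fix a tree $T=T_i$ in which $K^0$ is not elliptic. Then no excessive quasiconvex subgroup $K\leq K^0$ is elliptic in $T$. Such a $K$ has a minimal invariant subtree $T_K$, on which it acts cocompactly. Summing over orbits of vertices, put
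$$\kappa(K)=\sum_{v\in K\bs T_K}b_1(K_v).$$
Choose $K$ to minimize this nonnegative integer.

We may assume that all edges of $T_K$ have nontrivial stabilizers in $K$. Indeed, deleting the trivial edge groups writes $K$ as a free product of finite parts and a free group. One of these finite parts is excessive. It is quasiconvex by Lemma \ref{combination}, and its value of $\kappa$ is no larger, so we can use it in place of $K$.

The group $K$ is not cyclic. For the rest of the section, a \emph{small} subgroup means a quasiconvex subgroup of infinite index in $K$. Infinite cyclic subgroups of $K$ are small, and so are the vertex and edge stabilizers of $T_K$.

\begin{lemma}\label{cutting}
\begin{enumerate}
\item Let $K'$ have finite index in $K$, and let $e$ be an edge of $T_K$. Collapsing all edges outside $K'e$ gives a $K'$-tree with small vertex stabilizers.
\item If $V$ and $Q$ are small, then some small subgroup contains $V$ and a finite index subgroup of $Q$.
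\end{enumerate}
\end{lemma}

\begin{proof}
(1) The vertex stabilizers are finite parts of $K'$, so they are quasiconvex. The edge $e$ lies on the axis of an element of $K$. A power of that element lies in $K'$ and is not elliptic in the collapsed tree. Hence the vertex stabilizers have infinite index.

(2) Fix a vertex $o$ and an edge $e_0$ of $T_K$, and put $W=K_{e_0}$. Choose subtrees $S_V$ and $S_Q$ of $T_K$ containing $o$, which are invariant and cocompact under $V$ and $Q$ respectively. The set
$$\Sigma=\{k\in K:ke_0\subset S_V\cup S_Q\}$$
is a finite union of double cosets $VaW$ and $QaW$. By Lemma \ref{products} there is $k_0\in K\setminus V\Sigma$. By (Q2) there is a finite index normal subgroup $K_0$ of $K$ such that $K_0k_0$ misses $V\Sigma$.

Put $K'=VK_0$ and $e=k_0e_0$. Then no edge of $K'e$ lies in $S_V\cup S_Q$. In the tree of (1), the stabilizer of the image of $o$ therefore contains $V$ and $Q\cap K'$.
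\end{proof}

\subsection{The rigid partition}
For nontrivial $g,h\in K$, write $g\sim h$ if some small rigid subgroup contains nontrivial powers of both $g$ and $h$. This relation is reflexive and symmetric.

To see transitivity, suppose that $Q_1$ witnesses $g\sim h$ and $Q_2$ witnesses $h\sim k$. Take a small $A$ containing $Q_1$ and a finite index subgroup of $Q_2$. The rigid groups $Q_1$ and $A\cap Q_2$ share a power of $h$, so they fix the same point $x\in E_A$. By Proposition \ref{affine}, $A_x$ is small and rigid, and it witnesses $g\sim k$.

Let $\Omega$ be the set of equivalence classes. The group $K$ acts on $\Omega$ by conjugation. Denote the stabilizer of $\omega\in\Omega$ by $P_\omega$.

\begin{lemma}\label{trace}
Every small subgroup $V$ lies in a small subgroup $A$ with the following property. Two nontrivial elements of $V$ are equivalent if and only if they fix the same point of $E_A$.
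\end{lemma}

\begin{proof}
For small $A\geq V$, let $\nu(A)=\sum_{x\in V\bs E_A}b_1(V_x)$. This integer is at most $b_1(V)$, so we can choose $A$ to maximize it. Elements with the same fixed point $x$ lie in the small rigid group $A_x$, and are equivalent.

Conversely, suppose $g,h\in V$ are equivalent, with witness $Q$. Take a small $A^*$ containing $A$ and a finite index subgroup of $Q$. Then $g$ and $h$ fix the same point of $E_{A^*}$.

Each nontrivial $A_x$, for $x\in E_A$, is rigid, so it fixes a unique point of $E_{A^*}$. Hence each nontrivial $V_x$ lies in a unique stabilizer $V_y$ with $y\in E_{A^*}$. The groups $V_y$ are quasiconvex. Applying Proposition \ref{affine}(2) to their actions on $E_A$, we get
$$\nu(A)=\sum_{y\in V\bs E_{A^*}}\ \sum_{x\in V_y\bs E_A}b_1((V_y)_x)\leq\sum_{y\in V\bs E_{A^*}}b_1(V_y)=\nu(A^*).$$
By maximality, equality holds for each $y$. So every $V_y$ fixes a point of $E_A$. In particular $g$ and $h$ fix the same point of $E_A$.
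\end{proof}

\begin{lemma}\label{classes}
We have $P_\omega=\omega\cup\{1\}$ for every $\omega\in\Omega$. Moreover, statements (1)--(3) of Proposition \ref{affine} hold for the action of any small subgroup $V$ on $\Omega$.
\end{lemma}

\begin{proof}
An element of $\omega$ centralizes itself, so it preserves $\omega$. Conversely, let $1\neq k\in P_\omega$ and $g\in\omega$. Choose a small subgroup containing $k^n$ and $g^n$ for some $n>0$, and apply Lemma \ref{trace} to it. If $x\in E_A$ is the fixed point of $g^n$, the fixed point of $k^ng^nk^{-n}$ is $k^n\cdot x$. These two elements are equivalent, so $k^n\cdot x=x$. Hence $k\sim g$.

Thus every nontrivial element fixes exactly one point of $\Omega$, namely its own class. By Lemma \ref{trace}, the singular points of a small $V$ in $\Omega$ correspond equivariantly to its singular points in a suitable $E_A$. The second assertion follows.
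\end{proof}

\begin{lemma}\label{excessiveClass}
Some $P_\omega$ is excessive.
\end{lemma}

\begin{proof}
Suppose first that $H_k(K;M)\neq0$ with $k\geq4$. The Mayer--Vietoris sequence for $T_K$ contains
$$\bigoplus_vH_k(K_v,\Omega;M)\to H_k(K,\Omega;M)\to\bigoplus_eH_{k-1}(K_e,\Omega;M).$$
The outer terms vanish by Lemma \ref{classes}. By \eqref{LES}, some $H_k(P_\omega;M)$ is nonzero.

Suppose next that $b_k(K)>0$ with $k\geq2$. Fix an edge $e$ of $T_K$. Since $K_e$ is separable and has infinite index, it lies in a subgroup $K'\leq K$ of finite index greater than $b_{k-1}(K_e)$. The tree of Lemma \ref{cutting}(1) gives an exact sequence
$$\bigoplus_AH_k(A;\D)\to H_k(K';\D)\to H_{k-1}(K_e;\D),$$
where $A$ runs over one or two small subgroups. As $b_k(K')\geq[K:K']>b_{k-1}(K_e)$, the first map is nonzero. By Lemma \ref{classes} and \eqref{LES}, $H_k(A;\D)$ is spanned by the images of the groups $H_k(A\cap P_\omega;\D)$. These map to $H_k(K';\D)$ through $H_k(K'\cap P_\omega;\D)$. So $b_k(K'\cap P_\omega)>0$ for some $\omega$, and then $b_k(P_\omega)>0$.
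\end{proof}

\begin{lemma}\label{oneClass}
All nontrivial elements of $K$ are equivalent.
\end{lemma}

\begin{proof}
Let an excessive $P_\omega$ act on $T_K$, and take an excessive finite part $P$. The vertex stabilizers $P_\omega\cap K_v$ are quasiconvex by Lemma \ref{classes}. So $P$ is quasiconvex by Lemma \ref{combination}, and $\kappa(K)\leq\kappa(P)$ by minimality. Counting the $K$-orbits of pairs $(\eta,v)$ in two ways gives
$$\kappa(P)\leq\sum_{\eta\in K\bs\Omega}\ \sum_{v\in P_\eta\bs T_K}b_1(P_\eta\cap K_v)=\sum_{v\in K\bs T_K}\ \sum_{\eta\in K_v\bs\Omega}b_1(P_\eta\cap K_v)\leq\kappa(K).$$
The last inequality is Lemma \ref{classes}, applied to each $K_v$. Hence equality holds throughout, and every $K_v$ fixes a point of $\Omega$.

Edge stabilizers are nontrivial, so this point is unique and is the same for adjacent vertices. It is therefore the same for all vertices of $T_K$, and is fixed by $K$. By Lemma \ref{classes}, this class is $K\setminus\{1\}$.
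\end{proof}

\subsection{The crossing pair}
Fix a finite generating set $S$ of $K$ and a nontrivial $g\in K$. By Lemma \ref{cutting}(2), some small $V$ contains nontrivial powers of $g$ and of all $sgs^{-1}$ with $s\in S$. By Lemmas \ref{trace} and \ref{oneClass}, $V$ fixes a point $x$ of some $E_A$. Then $Q=A_x$ is small and rigid, and $Q\cap sQs^{-1}\neq1$ for all $s\in S$.

Suppose that $Q$ and $sQs^{-1}$ do not cross. Then one of their limit sets contains the other. After inverting $s$ if necessary, we have $\partial Q\subset s\,\partial Q\subset s^2\partial Q\subset\cdots$. The cosets $s^nQ$ with $n\geq0$ thus all pass uniformly close to a fixed point on a geodesic with endpoints in $\partial Q$. There are only finitely many such cosets, so $s^n\in Q$ for some $n>0$. It follows that $s\,\partial Q=\partial Q$.

This cannot happen for every $s\in S$, because $K$ acts minimally on $\partial K$ and $\partial Q$ is a nonempty proper closed subset. So $Q$ crosses one of its conjugates, which proves Proposition \ref{existence}.

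\section{Removing flats}\label{Sec-flats}

In this section $G=\pi_1(\X)$ is compact special and RFRS, but need not be hyperbolic. We show that its $L^2$-homology survives in a hyperbolic subgroup, and then assemble the proof of Theorem \ref{main}.

\begin{proposition}\label{hyperbolicSubgroup}
Suppose that $G$ does not contain $F_2\times F_2$, and that $b_k(G)>0$ for some $k\geq2$. Then $G$ has a hyperbolic compact special subgroup $A$ with $b_k(A)>0$.
\end{proposition}

Embed $G$ in a right-angled Artin group $\A_\Gamma$, so that $\tilde\X$ is a convex subcomplex of the universal cover of the Salvetti complex \cite{HW}. Vertices of that cover are identified with elements of $\A_\Gamma$. Call a subgroup of $G$ \emph{convex} if it acts cocompactly on a nonempty convex subcomplex of $\tilde\X$. Convex subgroups are compact special.

\subsection{Detecting abelian subgroups}
We recall Servatius' description of centralizers \cite{Se}. A nontrivial cyclically reduced element of $\A_\Gamma$ is a product of commuting \emph{pure factors}, whose supports are the join factors of its support. If there is only one factor, with support $\Delta$, the centralizer is the direct product of a cyclic subgroup of $\A_\Delta$ and the subgroup $\A_{\mathrm{lk}\Delta}$. We call such elements and their conjugates \emph{pure}.

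\begin{lemma}\label{finiteList}
If $G$ does not contain $F_2\times F_2$, there are nontrivial $z_1,\dots,z_m\in G$ with the following property. Every convex subgroup containing $\Z^2$ contains a nontrivial power of a $G$-conjugate of some $z_j$.
\end{lemma}

\begin{proof}
Consider the subgroups $G\cap u\A_\Delta u^{-1}$, where $u$ is a vertex of $\tilde\X$ and $\Delta$ is a full subgraph of $\Gamma$. They fall into finitely many $G$-conjugacy classes. Let the $z_j$ generate representatives of the infinite cyclic ones.

Let $A$ act cocompactly on a convex subcomplex $Y$, and suppose $\Z^2\leq A$. This $\Z^2$ contains a nontrivial element $a$ which is not pure. Indeed, suppose that it contains a pure element with support $\Delta$, which we conjugate to be cyclically reduced. Then it also contains a nontrivial element of $\A_{\mathrm{lk}\Delta}$, and the product of the two is not pure.

Projection to $Y$ does not increase displacement. So the displacement of $a$ is minimized at a vertex $u\in Y$, and $u^{-1}au$ is cyclically reduced. Let $a_1,a_2$ be two of its pure factors, with supports $\Delta_1,\Delta_2$. For $n>0$, the vertex $ua_i^n$ lies on a combinatorial geodesic from $u$ to $a^nu$, hence in $Y$. By cocompactness, $ua_i^nu^{-1}\in A$ for some $n>0$.

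The groups $P_i=G\cap u\A_{\Delta_i}u^{-1}$ generate their direct product. A nonabelian subgroup of $\A_\Gamma$ contains $F_2$ \cite{Bau}, so one $P_i$ is abelian. It centralizes $ua_i^nu^{-1}$ within $u\A_{\Delta_i}u^{-1}$, and is therefore cyclic. Thus $P_i$ is conjugate to some $\langle z_j\rangle$ and meets $A$ nontrivially.
\end{proof}

\subsection{Avoiding a conjugacy class}

\begin{lemma}\label{avoiding}
Let $A$ be convex with $b_k(A)>0$, and let $1\neq z\in G$. Then $A$ has a convex subgroup $B$ with $b_k(B)>0$ which contains no nontrivial power of any $G$-conjugate of $z$.
\end{lemma}

\begin{proof}
Choose a tree $T=T_i$ in which $z$ has an axis. For consecutive edges $e,e'$ of the axis, the elements of $G$ taking $e$ to $e'$ form at most one coset of $G_e$, and this coset is not $G_e$. Edge stabilizers are separable, and there are finitely many such pairs modulo $\langle z\rangle$. Hence some finite index normal subgroup $G'$ avoids all these cosets. The axes of all conjugates of $z$ then project to finitely many immersed loops in the finite graph $\Theta=G'\bs T$.

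By Marshall Hall's theorem, $\Theta$ has a finite regular cover in which all elevations of these loops are embedded. Some integral cohomology class of that cover is nonzero on every elevation. Pulling back along $G'\to\pi_1(\Theta)$, we obtain a finite index subgroup $G''$ and a homomorphism $\chi:G''\to\Z$. It vanishes on vertex stabilizers, and is injective on $G''\cap\langle z'\rangle$ for each conjugate $z'$ of $z$.

Put $A''=A\cap G''$ and $N=A''\cap\ker\chi$. Either $N=A''$ or \eqref{localization} applies, and in both cases $b_k(N)>0$. So some finite part $B$ of the action of $N$ on $T$ has $b_k(B)>0$. It acts cocompactly on a subtree $S$, with vertex stabilizers $N_v=A''_v$.

Let $Y$ be a convex subcomplex on which $A$ acts cocompactly. The vertices of $Y$ that project to $S$ span a subcomplex $Y_S$, which is nonempty if the finite part is large enough. It is an intersection of $Y$ with halfspaces, hence convex. The vertices of $Y$ over a vertex $v$ of $T$ form finitely many $A''_v$-orbits. So $B$ acts cocompactly on $Y_S$, and $B$ is convex.
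\end{proof}

Starting from $G$, apply Lemma \ref{avoiding} successively to the elements $z_1,\dots,z_m$ of Lemma \ref{finiteList}. The result is a convex subgroup $A$ with $b_k(A)>0$ that contains no $\Z^2$. A compact special group without $\Z^2$ is hyperbolic \cite{Ge}. This proves Proposition \ref{hyperbolicSubgroup}.

\subsection{Proof of Theorem \ref{main}}
Pass to a finite index subgroup, so that $G$ is compact special, RFRS and LERF.

Suppose first that $G$ is hyperbolic, and arrange the assumptions of Subsection \ref{Subsec-quasiconvex}. By Proposition \ref{crossingImpliesNonLERF}, no two rigid quasiconvex subgroups cross. By Proposition \ref{existence}, $G$ has cohomological dimension at most $3$, and $b_k(G)=0$ for all $k\geq2$. This proves (2), and it proves (1) for hyperbolic groups.

In general, $G$ does not contain $F_2\times F_2$, which is not LERF \cite{AG}. If $b_k(G)>0$ for some $k\geq2$, Proposition \ref{hyperbolicSubgroup} gives a hyperbolic compact special subgroup $A$ with $b_k(A)>0$. But $A$ is LERF, contradicting the case just treated. This proves (1). \qed

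\section{Applications}\label{Sec-applications}

The corollaries follow by combining Theorem \ref{main} with known fibering and cubulation results.

\begin{proof}[Proof of Corollary \ref{dimensionTwo}]
We have $b_2^{(2)}(G)=0$ by Theorem \ref{main}. An infinite finitely generated virtually RFRS group of rational cohomological dimension at most $2$ with this property is virtually free-by-cyclic. This is due to Fisher \cite[Theorem A]{Fi2}, and in the hyperbolic special case to Kielak and Linton \cite{KL}. Free-by-cyclic groups are coherent \cite{FH}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
Cubulated hyperbolic groups are virtually compact special \cite{Ag2}, and hyperbolic Coxeter groups are cubulated \cite{NR}. So (1) and (2) follow from Theorem \ref{main}(2).

The Euler characteristic is the alternating sum of the $L^2$-Betti numbers, and $b_0^{(2)}$ vanishes for infinite groups. Thus an infinite virtually compact special LERF group has Euler characteristic $-b_1^{(2)}\leq0$. This gives (3).

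In (4), relators are understood to be distinct up to inversion and cyclic permutation. The group is hyperbolic and cubulated \cite{Wi}. Its presentation complex is aspherical with positive Euler characteristic, so (3) applies.

Few-relator random presentations satisfy the hypotheses of (4) with probability tending to $1$. At density $0<d<1/6$, a random group is infinite, hyperbolic and cubulated, and its presentation is aspherical; see \cite{OW}. It has more relators than generators, so (3) applies again.
\end{proof}

\section{Conclusions}\label{Sec-conclusions}

In a cubulated hyperbolic group, dimension at least four or a nonzero higher $L^2$-Betti number forces two virtually fibered subgroups to cross. Their fibers can then be glued with nontrivial spirality, and separability fails. Our argument depends on the trees supplied by the cube complex, and it says nothing about groups without a cubulation. It also establishes coherence only in dimension two. This leaves the following questions.

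\begin{question}
Is every LERF cubulated hyperbolic group of dimension three coherent?
\end{question}

\begin{question}
Does Theorem \ref{main}(1) hold for all finitely presented virtually RFRS groups?
\end{question}

\begin{question}
Does Theorem \ref{main}(2) hold for hyperbolic groups which are not assumed to be cubulated?
\end{question}

\end{document}
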